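\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cO}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\bP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
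\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\begin{document}
\title[Purity and Barth theorems in flat cohomology]{Purity and Barth theorems in flat cohomology beyond complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove purity for $p$-primary flat cohomology, in degrees at most $2\depth R-\edim R$, for every singular Noetherian local ring $R$ of characteristic $p>\edim R-\depth R$. The same method gives a Barth theorem in projective space. As an application, we extend Grothendieck's factoriality theorem to Cohen--Macaulay rings in these characteristics.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}

The two basic vanishing theorems for flat cohomology in low degrees concern complete intersections. They are the purity theorem of \v{C}esnavi\v{c}ius--Scholze \cite[Thm.~1.1.1]{CS} and the Lefschetz theorem of Cotner--Zavyalov \cite{CZ}. Over $\mathbf C$, Barth \cite{Barth} and Larsen \cite{Larsen} showed that a Lefschetz theorem holds in degrees at most $2d-N$ for every smooth $d$-dimensional subvariety of $\bP^N$. Our main result is a purity theorem in the corresponding range, with no assumption on the singularities or on the number of equations.

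\begin{thm}\label{intro-1}(Theorem~\ref{purity})
Let $(R,\m)$ be a Noetherian local $\Fp$-algebra which is not a field, and suppose that $c\coloneqq\edim R-\depth R$ is less than $p$. For every finite flat commutative $R$-group scheme $G$ of $p$-power order,
\[
\rH^i_\m(R,G)=0\qquad\text{for } i\leq \depth R-c .
\]
\end{thm}

For hypersurfaces this is the range of \cite[Thm.~1.1.1]{CS}, and for other complete intersections the range in \cite{CS} is larger. For general local rings, \cite[Thm.~1.3.1]{CS} treats \'etale $G$, in a range which shrinks with the number of equations of $R$. We are not aware of an earlier purity theorem for $\mu_p$ in higher degrees that applies to general Cohen--Macaulay rings of small codimension.

\begin{rmk}
The bound is sharp for every $c\geq1$ (Example~\ref{sharp}). It is also special to $p$-primary coefficients: with $\Z/\ell$ in place of $G$, it fails for a determinantal ring of codimension two (Example~\ref{ell}).
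\end{rmk}

The projective counterpart says that, in the presence of Kodaira vanishing, Barth's theorem for flat cohomology follows from Barth's theorem for the structure sheaf.

\begin{thm}\label{intro-2}(Theorem~\ref{barth})
Let $k$ be a field of characteristic $p$, and let $X\subset\bP^N_k$ be a Cohen--Macaulay closed subscheme of pure dimension $d\geq1$ with $0<N-d<p$. Suppose that
\begin{enumerate}
\item $\rH^i(X,\cO_X(-s))=0$ for $i<d$ and $s>0$;
\item $\rH^i(\bP^N_k,\I_X)=0$ for $i\leq 2d-N+1$.
\end{enumerate}
Then, for every finite commutative $k$-group scheme $G$ of $p$-power order,
\[
\cone\big(\RG(\bP^N_k,G)\to\RG(X,G)\big)\in D^{\geq 2d-N+1}(\Z).
\]
\end{thm}

Both conditions hold if $X$ is arithmetically Cohen--Macaulay, and the second is necessary (Remark~\ref{necessary}). For coefficients of order prime to $p$ and syntomic $X$, the Barth theorem is known; see \cite{Lyu} and \cite{AB}.

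Theorem~\ref{intro-1} has the following consequences for line bundles and Brauer classes.

\begin{thm}\label{intro-3}(Theorem~\ref{picard} and Corollary~\ref{samuel})
Let $R$ and $c<p$ be as in Theorem~\ref{intro-1}, and let $U$ be the punctured spectrum of $R$.
\begin{enumerate}
\item If $\depth R\geq c+2$, then $\Pic(U)$ is torsion-free.
\item If $\depth R\geq c+3$, then $\Pic(U)=0$ and $\rH^2(R,\Gm)[p^\infty]\simeq\rH^2(U,\Gm)[p^\infty]$.
\item If $R$ is a Cohen--Macaulay quotient of a regular local ring and $R_\q$ is factorial for all primes $\q$ of height at most $c+2$, then $R$ is factorial.
\end{enumerate}
\end{thm}

For complete intersections, the vanishing of $\Pic(U)$ and the factoriality criterion (Samuel's conjecture) are due to Grothendieck \cite[Exp.~XI]{SGA2}. The statements on torsion and on Brauer classes are Gabber's conjectures, proved in characteristic $p$ in \cite{Gabber} and in general in \cite[Thm.~1.1.3]{CS}. The closest results outside that class are those of Ogus \cite{Ogus} and Hartshorne--Ogus \cite{HO}. They concern rings of small embedding codimension in characteristic $0$, with hypotheses on the singularities of $U$. Corollary~\ref{pic-scheme} gives the consequences of Theorem~\ref{intro-3} for Picard schemes.

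Our results are limited to equal characteristic $p$, and the lower bound on $p$ is used in an essential way. We have not settled the following.

\begin{question}
Do Theorems~\ref{intro-1} and~\ref{intro-2} hold for all $p$? If $X$ is smooth, can condition (1) of Theorem~\ref{intro-2} be dropped?
\end{question}

We now describe the proof. In \cite{CZ}, the case of $\mu_p$ is deduced from vanishing theorems for the cotangent complex and its exterior powers. That route is closed to us, since the cotangent complex of a non-syntomic scheme is unbounded. Instead we show that a \emph{map} vanishes. By Bragg--Olsson \cite{BO}, the cohomology of $\mu_p$ is computed by the difference $C-\iota$ of two maps from derived closed $1$-forms to the cotangent complex: the Cartier operator $C$ and the inclusion $\iota$. A closed form can be integrated to order $p-1$ along the diagonal. Together with Quillen's connectivity theorem, this shows that the essential part of $\iota$ factors through the derived self-intersection of $X$ in a regular ambient scheme. The self-intersection is a perfect complex on $X$, so its depth is easy to estimate. Hence $\iota$ is zero on cohomology in low degrees, where $C$ is an isomorphism.

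\subsection{Terminology}
We fix a prime $p$. Group schemes are commutative, and their cohomology is taken in the fppf topology. We write $\Omega^1$ for absolute differentials and $Z^1\subset\Omega^1$ for closed forms. Complexes are indexed cohomologically, and $\fib=\cone[-1]$. A simplicial abelian group is identified with its associated complex, so that $\pi_i=\rH^{-i}$. We set
\[
\tau\coloneqq\tau^{\geq 1-p}.
\]
For a Noetherian local ring $R$, we put $c(R)=\edim R-\depth R$.

\section{Closed one-forms and derived self-intersections}

In this section, we describe flat cohomology by differential forms and prove the factorization on which the paper rests.

Throughout, $Y$ is a regular separated Noetherian $\Fp$-scheme and $X\subset Y$ is a closed subscheme with ideal sheaf $\I$. All complexes of sheaves lie in the derived category of Zariski sheaves of abelian groups on $Y$.

\subsection{Group schemes of height one}

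Let $A$ be a regular $\Fp$-algebra. By Popescu's theorem, every polynomial $A$-algebra $P$ is a filtered colimit of smooth $\Fp$-algebras. In particular, $\Omega^1_A$ is flat. We also have two additive maps
\[
C,\ \iota\colon Z^1_P\to\Omega^1_P,
\]
the Cartier operator and the inclusion.

A finite locally free group scheme of height at most one is the same as a vector bundle (its Lie algebra) with a $p$-linear endomorphism \cite[Exp.~VII$_{\mathrm A}$, \S7]{SGA3}. For an $r\times r$ matrix $\Phi$, we denote by $G_\Phi$ the group whose Lie algebra is free on $e_1,\dots,e_r$ with $e_j^{[p]}=\sum_i\Phi_{ij}e_i$. Thus $G_0=\alpha_p$ and $G_1=\mu_p$.

\begin{thm}\label{hoobler}(\cite[Prop.~2.4]{AM}, \cite[Thms.~1.18 and 1.19]{BO})
Let $A$ be a regular $\Fp$-algebra, and let $\Phi$ be an $r\times r$ matrix over $A$.
\begin{enumerate}
\item For polynomial $A$-algebras $P$, there is a functorial isomorphism
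\[
\RG(P,G_\Phi)[1]\simeq\fib\big(C-\Phi\iota\colon (Z^1_P)^r\to(\Omega^1_P)^r\big).
\]
\item The functor $B\mapsto\RG(B,G_\Phi)$ on $A$-algebras is left Kan extended from finitely generated polynomial $A$-algebras. In particular, if $P_\bullet\to B$ is a simplicial resolution by polynomial $A$-algebras, then $\RG(B,G_\Phi)$ is the homotopy colimit of $\RG(P_\bullet,G_\Phi)$.
\end{enumerate}
\end{thm}

We will use a relative form of this theorem.

\begin{defn}\label{ZL}
For an affine open $\Spec A\subset Y$, write $X\cap\Spec A=\Spec B$. Let $P_\bullet\to B$ be the standard simplicial resolution by polynomial $A$-algebras; it is functorial in $A\to B$. We define $\cZ$ and $\cL$ to be the sheafifications of the complexes
\[
Z^1_{P_\bullet}/Z^1_A\qquad\text{and}\qquad\Omega^1_{P_\bullet}/\Omega^1_A .
\]
For a finite locally free $Y$-group scheme $G$, we define $\cC_G$ to be the sheafification of $\cone(\RG(A,G)\to\RG(B,G))$.
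\end{defn}

Each map $A\to P_n$ has a retraction, so the two quotients compute the corresponding cones. For a closed subset $Z\subset Y$, we have
\[
\RG_Z(Y,\cC_G)\simeq\cone\big(\RG_Z(Y,G)\to\RG_{Z\cap X}(X,G)\big).
\]

\begin{lemma}\label{triangles}
Let $\Phi$ be an $r\times r$ matrix over $\Gamma(Y,\cO_Y)$. There are exact triangles
\begin{gather}
\cC_{G_\Phi}[1]\longrightarrow\cZ^r\xrightarrow{\ C-\Phi\iota\ }\cL^r,\label{T1}\\
\I\otimes\Omega^1_Y[1]\longrightarrow\cL\longrightarrow L_{X/Y}.\label{T2}
\end{gather}
In both, the first term lies in $D^{\geq-1}$.
\end{lemma}

\begin{proof}
Theorem~\ref{hoobler} gives \eqref{T1}. Since $A$ is reduced and $G_\Phi$ is infinitesimal, $G_\Phi(A)=0$. Hence $\cC_{G_\Phi}\in D^{\geq0}$.

For \eqref{T2}, we use the termwise exact sequence
\[
0\to\Omega^1_A\otimes_A(P_\bullet/A)\to\Omega^1_{P_\bullet}/\Omega^1_A\to\Omega^1_{P_\bullet/A}\to0 .
\]
Its last term computes $L_{B/A}$. If $I=\ker(A\to B)$, then $P_\bullet/A\simeq I[1]$. As $\Omega^1_A$ is flat, the first term is $I\otimes_A\Omega^1_A[1]$.
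\end{proof}

\subsection{Integration along the diagonal}

We start with the truncated Poincar\'e lemma, stated so that its functoriality is clear.

\begin{lemma}\label{poincare}
Let $B$ be an $\Fp$-algebra, and let $Q$ be a polynomial $B$-algebra with an augmentation $Q\to B$ whose kernel is $K$. For every closed form $\omega\in\Omega^1_{Q/B}$, there is a unique element $\int\omega\in K/K^p$ such that
\[
d\big(\textstyle\int\omega\big)\equiv\omega \pmod{K^{p-1}\Omega^1_{Q/B}} .
\]
The map $\omega\mapsto\int\omega$ is additive and commutes with morphisms of augmented polynomial $B$-algebras. The image of $\int\omega$ in $K/K^2=\Omega^1_{Q/B}\otimes_QB$ is the image of $\omega$.
\end{lemma}

\begin{proof}
After translating the variables, we may write $Q=B[\xi_s]$ and $K=(\xi_s)$. Give $\xi_s$ and $d\xi_s$ weight one, and let $h$ be contraction with the Euler vector field. Then $dh+hd$ is multiplication by $w$ in weight $w$.

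Each homogeneous component $\omega_w$ of $\omega$ is closed, so $\sum_{w=1}^{p-1}w^{-1}h(\omega_w)$ has the required property. The same identity shows that $d$ is injective on functions of weight $1,\dots,p-1$. This gives uniqueness, which implies additivity and functoriality. The last assertion follows by reducing the congruence modulo $K$.
\end{proof}

The second input is the theorem that makes Quillen's fundamental spectral sequence converge.

\begin{thm}\label{quillen}(\cite[Thm.~6.12]{Quillen})
Let $A\to B$ be a surjection of rings, let $P_\bullet\to B$ be the standard simplicial resolution, and put $K_\bullet=\ker(P_\bullet\otimes_AB\to B)$. Then $\pi_i(K_\bullet^n)=0$ for $i<n$.
\end{thm}

We can now prove the factorization.

\begin{thm}\label{factor}
Suppose that $\mathcal Tor_i^{\cO_Y}(\cO_X,\cO_X)=0$ for all $i\geq p$.
\begin{enumerate}
\item The composition $\tau\cZ\xrightarrow{\iota}\tau\cL\to\tau L_{X/Y}$ factors through $\I\otimes^L_{\cO_Y}\cO_X[1]$.
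\item The triangles \eqref{T1} and \eqref{T2} remain exact when $\tau$ is applied to their second and third terms.
\end{enumerate}
\end{thm}

\begin{proof}
In the notation of Definition~\ref{ZL}, put $K_\bullet=\ker(P_\bullet\otimes_AB\to B)$, and let $\cK^n$ be the sheafification of $K_\bullet^n$. We have $K_\bullet\simeq(P_\bullet/A)\otimes_AB$ with $P_\bullet/A$ termwise free. Therefore
\[
\cK\simeq\I\otimes^L\cO_X[1],\qquad\cK/\cK^2\simeq L_{X/Y}.
\]
For $i>0$, the sheaf $\mathcal H^{-i}(\cK)$ is $\mathcal Tor_i(\cO_X,\cO_X)$. Our hypothesis thus says that $\cK\simeq\tau\cK$.

Theorem~\ref{quillen} gives $\cK^p\in D^{\leq-p}$. Hence $\cK\to\cK/\cK^p$ is an isomorphism on cohomology sheaves in degrees at least $1-p$, and
\begin{equation}\label{key}
\tau(\cK/\cK^p)\simeq\I\otimes^L\cO_X[1].
\end{equation}

An element of $Z^1_{P_n}$ defines a closed relative form on the augmented polynomial $B$-algebra $P_n\otimes_AB$. This form is zero if the element comes from $A$. So Lemma~\ref{poincare} gives a map of simplicial abelian groups
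\[
\textstyle\int\colon Z^1_{P_\bullet}/Z^1_A\to K_\bullet/K_\bullet^p ,
\]
functorial in $A\to B$. Its composition with $K_\bullet/K_\bullet^p\to K_\bullet/K_\bullet^2$ is the natural map. Thus $\cZ\to\cL\to L_{X/Y}$ factors through $\cK/\cK^p$. Applying $\tau$ and using \eqref{key}, we get (1).

For (2), let $f\colon M\to M'$ be the second map in either triangle. It suffices to show that $\mathcal H^j(f)$ is an isomorphism for $j\leq-p$. Since $\fib(f)\in D^{\geq-1}$, the map $\mathcal H^j(f)$ is bijective for $j\leq-3$ and injective for $j=-2$. This settles the case $p\geq3$.

If $p=2$, it is enough to see that $\mathcal H^{-2}(M')=0$. As $\cK^2\in D^{\leq-2}$, the sheaf $\mathcal H^{-2}(L_{X/Y})$ is a quotient of $\mathcal H^{-2}(\cK)=0$. By \eqref{T2}, the sheaf $\mathcal H^{-2}(\cL)$ injects into it, so it vanishes too.
\end{proof}

\section{Lefschetz and purity theorems for flat cohomology}

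\subsection{Height one coefficients}

In this section, we prove a Lefschetz criterion from which both Theorem~\ref{intro-1} and Theorem~\ref{intro-2} will follow. Its hypotheses do not involve the cotangent complex of $X$.

\begin{thm}\label{criterion}
Let $Y$ be a regular separated Noetherian $\Fp$-scheme, and let $X\subset Y$ be a closed subscheme with ideal sheaf $\I$ such that $\mathcal Tor_i^{\cO_Y}(\cO_X,\cO_X)=0$ for $i\geq p$. Let $Z\subset Y$ be a closed subset, and let $m$ be an integer such that
\begin{enumerate}
\item[(a)] $\RG_Z(Y,\I)\in D^{\geq m+1}$;
\item[(b)] $\RG_Z(Y,\I\otimes\Omega^1_Y)\in D^{\geq m}$;
\item[(c)] $\RG_Z(Y,\I\otimes^L\cO_X)\in D^{\geq m}$.
\end{enumerate}
Then, for every square matrix $\Phi$ over $\Gamma(Y,\cO_Y)$,
\[
\cone\big(\RG_Z(Y,G_\Phi)\to\RG_{Z\cap X}(X,G_\Phi)\big)\in D^{\geq m}(\Z).
\]
\end{thm}

\begin{proof}
Write $h^j(M)=\rH^j_Z(Y,\tau M)$. By Theorem~\ref{factor}(2), the conclusion for $G_\Phi$ is equivalent to the following assertion:
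\begin{equation}\label{star}
\begin{gathered}
C-\Phi\iota\colon h^j(\cZ)^r\to h^j(\cL)^r\\
\text{is injective for } j\leq m-2\text{ and surjective for } j\leq m-3.
\end{gathered}
\end{equation}

Consider first $\Phi=0$ and $r=1$. The resolution of $\alpha_p$ by $\mathbf G_a$ identifies $\RG_Z(Y,\cC_{\alpha_p})$ with the fiber of Frobenius on $\RG_Z(Y,\I)[1]$. This lies in $D^{\geq m}$ by (a). So \eqref{star} holds for the map $C$.

It now suffices to show that $\iota\colon h^j(\cZ)\to h^j(\cL)$ is zero for $j\leq m-2$. For such $j$, condition (b) and the truncated triangle \eqref{T2} show that $h^j(\cL)\to h^j(L_{X/Y})$ is injective. By Theorem~\ref{factor}(1), the composition $h^j(\cZ)\to h^j(L_{X/Y})$ factors through $\rH^{j+1}_Z(Y,\I\otimes^L\cO_X)$. This group vanishes by (c).
\end{proof}

\subsection{Subschemes of projective space}

To apply Theorem~\ref{criterion} to $\bP^N_k$, we deduce (c) from Kodaira vanishing by means of the Koszul resolution of the diagonal. The estimate is a form of Arapura's subadditivity of Frobenius amplitude \cite{Arapura}.

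\begin{thm}\label{barth}
Let $X\subset\bP^N_k$ satisfy the hypotheses of Theorem~\ref{intro-2}, and let $G$ be a finite $k$-group scheme of $p$-power order. Then
\[
\cone\big(\RG(\bP^N_k,G)\to\RG(X,G)\big)\in D^{\geq 2d-N+1}(\Z).
\]
\end{thm}

\begin{proof}
Put $Y=Z=\bP^N_k$ and $m=2d-N+1$, so that $m\leq d$. The local rings of $X$ have projective dimension $N-d<p$ over those of $Y$. Hence the Tor condition of Theorem~\ref{criterion} holds. Condition (a) is hypothesis (2). Hypothesis (1) and the inequality $d<N$ give
\begin{equation}\label{kod}
\RG(Y,\I(-s))\in D^{\geq d+1}\qquad\text{for } s>0 .
\end{equation}
The sheaf $\Omega^1_Y$ is an extension of $\Omega^1_{Y/k}$ by the free sheaf $\Omega^1_k\otimes_k\cO_Y$. So (b) follows from (a), \eqref{kod}, and the Euler sequence.

We turn to (c). The diagonal of $Y\times_kY$ has a resolution with $\cO(-s)\boxtimes\Omega^s_{Y/k}(s)$ in degree $-s$. Thus $\RG(Y,\I\otimes^L\cO_X)$ has a finite filtration with graded pieces
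\[
\RG(X,\cO_X(-s))\otimes_k\RG\big(Y,\I\otimes\Omega^s_{Y/k}(s)\big)[s],\qquad 0\leq s\leq N .
\]
The piece with $s=0$ lies in $D^{\geq m+1}$ by (a). For $s>0$, the Koszul complex gives a resolution of $\Omega^s_{Y/k}(s)$ of length $N-s$ by sums of line bundles of negative degree. By \eqref{kod},
\[
\RG\big(Y,\I\otimes\Omega^s_{Y/k}(s)\big)\in D^{\geq d+1-N+s}.
\]
Since $\RG(X,\cO_X(-s))\in D^{\geq d}$, this piece lies in $D^{\geq m}$. This proves (c), and hence the theorem for $G$ of height at most one.

A connected $G$ is filtered by the kernels of the powers of Frobenius, with quotients of height at most one. By the connected--\'etale sequence, it remains to treat \'etale $G$. Galois descent reduces us to the case of a separably closed $k$, and then to $G=\Z/p$. In that case the cone is the fiber of $F-1$ on $\RG(Y,\I)[1]$, which lies in $D^{\geq m}$.
\end{proof}

\begin{rmk}\label{necessary}
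Suppose that $k$ is algebraically closed. On the first nonzero cohomology group of $\RG(Y,\I)[1]$, at least one of $F$ and $F-1$ has a nonzero kernel. So the conclusion of Theorem~\ref{barth} for $\alpha_p$ and $\Z/p$ implies hypothesis (2).
\end{rmk}

\subsection{Local rings and finite flat coefficients}

In this section, we prove Theorem~\ref{intro-1}. A finite flat group scheme over a local ring need not have a flat Frobenius kernel, so the d\'evissage above is not available. We use a smooth resolution instead, and compare $R$ with its perfection.

\begin{thm}\label{purity}
Let $(R,\m)$ be a Noetherian local $\Fp$-algebra which is not a field, with $c(R)<p$. Let $G$ be a finite flat $R$-group scheme of $p$-power order. Then $\rH^i_\m(R,G)=0$ for $i\leq\depth R-c(R)$.
\end{thm}

\begin{proof}
Put $\delta=\depth R$, $c=c(R)$, and $e=\delta-c$. For a regular local ring $A$ which is not a field, local flat cohomology with finite flat coefficients vanishes in degrees at most $\dim A$ \cite[Thm.~1.1.1]{CS}. So we assume that $c\geq1$.

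The groups $\rH^i_\m(R,G)$ are unchanged by completion \cite[Thm.~1.2.1]{CS}. We may therefore write $R=A/I$, where $A$ is a power series ring in $\edim R$ variables over a field. By the Auslander--Buchsbaum formula, $R$ has projective dimension $c$ over $A$.

\smallskip
{\it Step 1. The theorem holds if $G$ has height at most one.} The Lie algebra of $G$ is free, so $G$ is the reduction of $G_\Phi$ for a matrix $\Phi$ over $A$. We apply Theorem~\ref{criterion} to $Y=\Spec A$, its closed point $Z$, and $m=e+1\leq\delta$.

The Tor condition holds because $c<p$. The module $I$ has depth $\delta+1$ and $\Omega^1_A$ is flat, which gives (a) and (b). The complex $I\otimes^L_AR$ is represented by finite free $R$-modules in degrees $[1-c,0]$. Its local cohomology thus lies in $D^{\geq\delta-c+1}$, which is (c).

We conclude that $\rH^i_Z(A,G_\Phi)\to\rH^i_\m(R,G)$ is surjective for $i\leq e$. Its source is zero, since $e<\dim A$.

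\smallskip
{\it Step 2. For any $G$ and any $i\leq e$, pullback along the absolute Frobenius of $R$ gives an injection $\rH^i_\m(R,G)\to\rH^i_\m(R,G^{(p)})$.} Choose B\'egueri's resolution \cite[\S1.4]{CS}
\[
0\to G\to H_0\to H_1\to0
\]
by smooth affine $R$-group schemes. The relative Frobenius $H_j\to H_j^{(p)}$ is an fppf surjection. Its kernel $H_j[F]$ is finite locally free of height at most one. As complexes of fppf sheaves,
\[
\fib\big(G\to G^{(p)}\big)\simeq\fib\big(H_0[F]\to H_1[F]\big).
\]
By Step 1, the local cohomology of this complex lies in $D^{\geq e+1}$. So the relative Frobenius of $G$ is injective on $\rH^i_\m$ for $i\leq e$.

It remains to identify this map with the pullback. The flat cohomology of $G$ is the \'etale cohomology of $[H_0\to H_1]$. For an \'etale $R$-algebra $B$, Frobenius induces an isomorphism $B\otimes_{R,F}R\simeq B$. Under it, the pullback $H_j(B)\to H_j^{(p)}(B\otimes_{R,F}R)$ is the relative Frobenius. So both maps come from the same morphism of complexes of \'etale sheaves.

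\smallskip
{\it Step 3. Passage to the perfection.} We apply Step 2 to all Frobenius twists of $G$ and pass to the colimit. This gives injections
\[
\rH^i_\m(R,G)\hookrightarrow\rH^i_\m(R_{\mathrm{perf}},G)\qquad\text{for } i\leq e .
\]
An $R$-regular sequence of length $\delta$ in $\m$ stays regular in $R_{\mathrm{perf}}$, because its $p$-power iterates are $R$-regular. By \cite[Thm.~1.1.5]{CS}, for a perfect $\Fp$-algebra and a finite locally free group of $p$-power order, cohomology with supports vanishes in degrees less than the length of any regular sequence vanishing on the support. Since $e<\delta$, the target above is zero.
\end{proof}

The next two examples show that neither the range nor the restriction on the order of $G$ can be relaxed.

\begin{example}\label{sharp}
Let $k$ be algebraically closed and $c\geq1$. Let $R$ be the completed local ring at the vertex of the cone over the Segre variety $\bP^1_k\times\bP^c_k\subset\bP^{2c+1}_k$. Then $c(R)=c$ and $\depth R-c=2$, but $\rH^3_\m(R,\mu_p)\neq0$. Moreover, $R$ is regular in codimension $c+1$ and is not factorial.
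\end{example}

\begin{proof}
The ring $R$ is Cohen--Macaulay of dimension $c+2$ and embedding dimension $2c+2$. The blow-up of its closed point is regular, with exceptional divisor $\bP^1\times\bP^c$. Extending line bundles from the punctured spectrum $U$ to the blow-up and restricting to this divisor gives a surjection
\[
\Pic(U)\to\Pic(\bP^1\times\bP^c)/\Z[\cO(1,1)]\simeq\Z .
\]
So $R$ is not factorial, and $\Pic(U)/p\neq0$. The Kummer sequence embeds $\Pic(U)/p$ into $\rH^2(U,\mu_p)$. As $R$ is strictly henselian, $\rH^2(R,\mu_p)=0$, so $\rH^2(U,\mu_p)$ embeds into $\rH^3_\m(R,\mu_p)$.
\end{proof}

\begin{example}\label{ell}
Let $k$ be algebraically closed and let $\ell\neq p$ be a prime. Let $R$ be the local ring at the origin of the variety $T\subset\mathbf A^{12}_k$ of $3\times4$ matrices of rank at most $2$. Then $c(R)=2$ and $\depth R-c(R)=8$, but $\rH^8_\m(R,\Z/\ell)\neq0$.
\end{example}

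\begin{proof}
By the Hilbert--Burch theorem, $T$ is Cohen--Macaulay of codimension two. Choosing the rows one at a time exhibits $V=\mathbf A^{12}\smallsetminus T$ as an iterated Zariski fibration with fibers $\mathbf A^j\times(\mathbf A^{4-j}\smallsetminus0)$ for $j=0,1,2$. Hence $\rH^{15}(V,\Z/\ell)\neq0$, and Poincar\'e duality gives
\[
\rH^8_c(T,\Z/\ell)\simeq\rH^9_c(V,\Z/\ell)\neq0 .
\]
For a cone, cohomology with compact support agrees with cohomology supported at the vertex.
\end{proof}

\subsection{Picard groups, Brauer groups, and factoriality}

In this section, we prove Theorem~\ref{intro-3}. Theorem~\ref{purity} controls the $p$-torsion of the Picard group. For the rest, we compare the two pullbacks of a line bundle near the diagonal, following Fulton--Hansen \cite{FH} and Faltings \cite{Faltings}. We need the following algebraization theorem, which goes back to \cite{Faltings}.

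\begin{thm}\label{algebraization}(\cite[Tag 0DXQ]{Stacks})
Let $S$ be a complete Noetherian local ring with punctured spectrum $U_S$, and let $\dd$ be a proper ideal generated by $n$ elements. Let $\mathcal F$ be a coherent sheaf on $U_S$ such that $\dim S/\q\geq n+2$ for every associated point $\q$ of $\mathcal F$. Then every element of $\lim_r\rH^0(U_S,\mathcal F/\dd^r\mathcal F)$ comes from a section of $\mathcal F$ on an open neighborhood of $U_S\cap\mathrm V(\dd)$.
\end{thm}

We fix some notation. Let $R=k[[x_1,\dots,x_n]]/I$ with $n=\edim R$ and $\delta=\depth R$, and let $U$ be its punctured spectrum. Note that
\[
\delta-c(R)=2\delta-n .
\]
The ring $S=R\,\widehat\otimes_kR$ has depth $2\delta$. Put $t_i=x_i\otimes1-1\otimes x_i$ and $\dd=(t_1,\dots,t_n)$, so that $S/\dd=R$. Let $p_1,p_2\colon\Spec S\to\Spec R$ be the projections, and set $U'=p_1^{-1}(U)\cap p_2^{-1}(U)$. This open set contains $U_S\cap\mathrm V(\dd)\simeq U$. For a line bundle $L$ on $U$, we consider the line bundle
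\[
\cN_L=p_1^*L\otimes p_2^*L^{-1}
\]
on $U'$.

\begin{lemma}\label{formal}
Suppose that $2\delta\geq n+2$. If the sheaves $\cN_L/\dd^r\cN_L$ have a compatible system of generating sections, then $L$ is trivial.
\end{lemma}

\begin{proof}
Let $M$ be the $R$-dual of a finite module extending $L^{-1}$, and let $M'$ be the $R$-dual of a finite module extending $L$. Then $M$ and $M'$ extend $L$ and $L^{-1}$. They embed into free modules and have depth at least two.

The module $N=M\,\widehat\otimes_kM'$ extends $\cN_L$. The functor $\widehat\otimes_k$ is exact on finite modules in each variable. So $N$ embeds into a free $S$-module, and it has depth at least two along both $p_1^{-1}(\m)$ and $p_2^{-1}(\m)$. In particular, $\Gamma(U',\cN_L)=N$. Every associated prime $\q$ of $N$ is associated to $S$, so $\dim S/\q\geq2\delta\geq n+2$.

By Theorem~\ref{algebraization}, $\cN_L$ is trivial on an open set $V\subset U'$ containing $U_S\cap\mathrm V(\dd)$. The complement $W=\Spec S\smallsetminus V$ meets $\mathrm V(\dd)$ only in the closed point, so $\dim W\leq n$. Hence $S$ has depth at least $2\delta-n\geq2$ along $W$, and
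\[
N=\Gamma(U',\cN_L)=\Gamma(V,\cN_L)\simeq\Gamma(V,\cO)=S .
\]
Thus $(M/\m M)\otimes_k(M'/\m M')$ is one-dimensional. So $M$ is cyclic, and a generator of $M$ trivializes $L$.
\end{proof}

The next lemma needs no assumption on the size of $p$.

\begin{lemma}\label{p-torsion}
Let $R$ be a Noetherian local $\Fp$-algebra with punctured spectrum $U$.
\begin{enumerate}
\item If $\depth R\geq c(R)+2$, then $\Pic(U)$ has no torsion of order prime to $p$.
\item If $\depth R\geq c(R)+3$, then $\Pic(U)$ is killed by a power of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\depth R\geq2$, a line bundle $L$ on $U$ is trivial if and only if $\Gamma(U,L)$ is free of rank one. This can be checked after completion, so we are in the situation above.

Suppose that $L$ has order $\ell$ prime to $p$. Then $L$ comes from a $\mu_\ell$-torsor. The two pullbacks of this torsor to $U'$ agree on $\mathrm V(\dd)$. As they are \'etale, the identification extends uniquely to all $\mathrm V(\dd^r)$. Lemma~\ref{formal} now gives (1).

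For (2), put $K_r=S\otimes^L_{\Z[t]}\Z[t]/(t)^r$, where $t=(t_1,\dots,t_n)$. Then $K_1$ is the Koszul complex, $\rH^0(K_r)=S/\dd^r$, and the fiber of $K_{r+1}\to K_r$ is a finite sum of copies of $K_1$. The local cohomology of $K_1$ at the closed point lies in $D^{\geq2\delta-n}\subset D^{\geq3}$. Since $K_1$ is supported on $\mathrm V(\dd)$, we get
\[
\rH^1(U',K_1)=\rH^1(U_S,K_1)=0 .
\]

The cohomology modules of $K_1$ are finite and killed by $\dd$. By the Artin--Rees lemma, $K_1$ is isomorphic in $D(S)$ to a bounded complex of modules killed by some $\dd^a$. Choose a power $q\geq a$ of $p$.

Let $L$ be any line bundle on $U$. Near $\mathrm V(\dd)$, the bundle $\cN_L$ has transition functions in $1+\dd$. Hence $\cN=\cN_{L^q}$ is trivial modulo $\dd^a$, and $\cN\otimes K_1\simeq K_1$ on $U'$. This has two consequences. First, there is a class in $\rH^0(U',\cN\otimes K_1)$ whose image generates $\cN/\dd\cN$. Second, $\rH^1(U',\cN\otimes K_1)=0$, so this class lifts successively to all $\rH^0(U',\cN\otimes K_r)$. The images of the lifts are compatible generating sections of the sheaves $\cN/\dd^r\cN$. By Lemma~\ref{formal}, $L^q$ is trivial.
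\end{proof}

\begin{thm}\label{picard}
Let $R$ be a Noetherian local $\Fp$-algebra with $c(R)<p$, and let $U$ be its punctured spectrum.
\begin{enumerate}
\item If $\depth R\geq c(R)+2$, then $\Pic(U)$ is torsion-free.
\item If $\depth R\geq c(R)+3$, then $\Pic(U)=0$ and the map $\rH^2(R,\Gm)[p^\infty]\to\rH^2(U,\Gm)[p^\infty]$ is an isomorphism.
\end{enumerate}
\end{thm}

\begin{proof}
In case (1), Theorem~\ref{purity} shows that $\rH^1(R,\mu_p)\to\rH^1(U,\mu_p)$ is surjective. Since $\Pic(R)=0$, the Kummer sequence gives $\Pic(U)[p]=0$. Lemma~\ref{p-torsion}(1) handles the other primes.

In case (2), $\Pic(U)$ is torsion-free by (1) and torsion by Lemma~\ref{p-torsion}(2), so it vanishes. Therefore $\rH^2(-,\mu_{p^a})=\rH^2(-,\Gm)[p^a]$ for both $R$ and $U$. By Theorem~\ref{purity}, the groups $\rH^2_\m(R,\mu_{p^a})$ and $\rH^3_\m(R,\mu_{p^a})$ vanish, which gives the isomorphism.
\end{proof}

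\begin{cor}\label{samuel}
Let $R$ be a Cohen--Macaulay local $\Fp$-algebra which is a quotient of a regular local ring, and suppose that $c=c(R)<p$. If $R_\q$ is factorial for all primes $\q$ of height at most $c+2$, then $R$ is factorial.
\end{cor}

\begin{proof}
Write $R=A/I$ with $A$ regular of dimension $\edim R$. Then $R$ has projective dimension $c$ over $A$, so $c(R_\q)\leq c$ for every prime $\q$. We show by induction on the height that $R_\q$ is factorial.

If $\q$ has height at least $c+3$, then $R_\q$ is parafactorial by Theorem~\ref{picard}(2). Its punctured spectrum is locally factorial by induction. A parafactorial Noetherian local ring with locally factorial punctured spectrum is factorial \cite[Exp.~XI, Cor.~3.10]{SGA2}.
\end{proof}

By Example~\ref{sharp}, the number $c+2$ cannot be lowered. We end with the consequence for Picard schemes.

\begin{cor}\label{pic-scheme}
Let $k$ be a field of characteristic $p$, and let $X\subset\bP^N_k$ be an arithmetically Cohen--Macaulay closed subscheme of dimension $d$ with $0<N-d<p$.
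\begin{enumerate}
\item If $2d\geq N+1$, then $\Pic(X)/\Z[\cO_X(1)]$ is torsion-free and $\mathbf{Pic}^\tau_{X/k}$ is trivial.
\item If $2d\geq N+2$, then $\cO_X(1)$ defines an isomorphism $\underline\Z\simeq\mathbf{Pic}_{X/k}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $R$ be the local ring at the vertex of the affine cone over $X$, with punctured spectrum $U$. Then $\depth R=d+1$ and $c(R)\leq N-d$.

Suppose that a line bundle $L$ on $X$ becomes trivial on $U$. Then the graded module $\bigoplus_j\rH^0(X,L(j))$ is free of rank one at the vertex, hence graded free. So $L$ is a power of $\cO_X(1)$. Thus $\Pic(X)/\Z[\cO_X(1)]$ embeds into $\Pic(U)$. By Theorem~\ref{picard}, this quotient is torsion-free in case (1) and zero in case (2). The same holds over $\overline k$.

Since $d\geq2$, we have $\rH^0(X,\cO_X)=k$ and $\rH^1(X,\cO_X)=0$. Hence $\mathbf{Pic}_{X/k}$ is \'etale, with group of geometric points $\Pic(X_{\overline k})$. The assertions about the Picard scheme follow.
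\end{proof}

\end{document}
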